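\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\operatorname{Ham}_{\mathrm c}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\x}{\times}
\newcommand{\sub}{\subseteq}
\newcommand{\wo}{\setminus}
\renewcommand{\phi}{\varphi}

\title[Coisotropic Submanifolds with Zero Displacement Energy]{Coisotropic Submanifolds with Zero Displacement Energy, and Symplectic Squeezing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\om)$ be any symplectic manifold of dimension $2n$, and $3\leq k\leq n-1$. We construct a closed coisotropic submanifold $N\sub M$ of codimension $k$ whose displacement energy is zero. In fact, every compactly supported Hamiltonian diffeomorphism of $M$ is a Hofer limit of ones supported away from $N$. This disproves Ginzburg's conjecture on the persistence of coisotropic intersections, in its Hofer form, and Usher's conjecture on the Chekanov--Hofer pseudometric, already in $\R^8$. As an application, we obtain closed coisotropic submanifolds of $\R^{2n}$ that can be squeezed into arbitrarily thin symplectic cylinders.
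\end{abstract}

\maketitle
\tableofcontents

\section{Main results}\label{sec:main}

\subsection*{Displacement of coisotropic submanifolds}
Given a symplectic manifold $(M,\om)$, we write $\Ham(M)$ for its group of compactly supported Hamiltonian diffeomorphisms and $\|\cdot\|$ for the Hofer norm (see Section \ref{sec:back}). The \emph{displacement energy} of a compact set $N\sub M$ is
\[e(N):=\inf\big\{\|\phi\|\,\big|\,\phi\in\Ham(M),\ \phi(N)\cap N=\emptyset\big\}.\]
Before one can count the intersections of a coisotropic submanifold with its Hamiltonian images, one has to know that there are any.

\medskip
\noindent{\bf Question A:} If $M$ is geometrically bounded, for instance closed or equal to $\R^{2n}$, does every closed coisotropic submanifold $N\sub M$ satisfy $e(N)>0$?
\medskip

The answer is yes for Lagrangian submanifolds, by Chekanov's theorem \cite{Ch1}. Ziltener \cite[Theorem 1]{Zi1} extended that theorem to \emph{regular} coisotropic submanifolds, those whose isotropic leaves are the fibers of a fiber bundle. For these, a Hofer-small diffeomorphism even maps some point of $N$ into its own leaf. The general question was posed by Ginzburg \cite[Question 1.1]{Gi}, who conjectured a positive answer.

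Usher made a companion conjecture. The set of Hamiltonian images of $N$ carries the \emph{Chekanov--Hofer pseudometric}
\[\delta(N_0,N_1):=\inf\big\{\|\phi\|\,\big|\,\phi\in\Ham(M),\ \phi(N_0)=N_1\big\}.\]
Conjecture 1.2 in \cite{Us2} says that for a closed submanifold of a geometrically bounded manifold, $\delta$ is non-degenerate exactly if the submanifold is coisotropic. Usher proved that this condition is necessary. He calls $N$ \emph{weightless} if $\delta$ vanishes identically.

Both conjectures turn out to be false.

\begin{thm}\label{thm:main}
Let $(M,\om)$ be a symplectic manifold of dimension $2n$, and $3\leq k\leq n-1$. Then every non-empty open subset of $M$ contains a non-empty, closed, connected coisotropic submanifold $N$ of codimension $k$, such that $\Ham(M\wo N)$ is dense in $\Ham(M)$ for the Hofer metric.
\end{thm}

\begin{cor}\label{cor:e}
Every symplectic manifold of dimension $2n$ contains, for each $3\leq k\leq n-1$, a closed, connected coisotropic submanifold $N$ of codimension $k$ that is weightless and satisfies $e(N)=0$.
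\end{cor}

The smallest example is a five-dimensional submanifold of $\R^8$. Thus, if regularity is dropped from the hypotheses of Ziltener's theorem, one loses not only the leafwise fixed points, but all intersection points.

\subsubsection*{Idea of the proof of Theorem \ref{thm:main}}
The submanifold is a product of a torus and a circle bundle over a coisotropic submanifold $N^0\sub\C P^{n-k}\x\R^4$ of codimension two. The characteristic foliation of $N^0$ has vanishing cycles: certain leafwise loops are contractible in their leaves outside a ball in a transversal, and have non-trivial holonomy inside that ball. Such a holonomy map is induced by a Hamiltonian isotopy that preserves $N^0$ and is supported over a slightly larger ball.

We take two vanishing cycles whose balls barely overlap. Their holonomies do not commute, although the supports of the two isotopies can be separated with little energy. This yields a Hofer-small Hamiltonian loop that acts non-trivially on the transversal (Key Lemma \ref{le:key}). A concatenation of many Hofer-small loops is still Hofer-small. Averaging over the remaining holonomy, we therefore obtain a Hofer-small path whose Hamiltonian is close to $1$ wherever the image of a fixed open set meets $N^0$ (Lemma \ref{le:average}). Its suspension, for which the circle direction serves as time, moves a fixed open set off the circle bundle. Usher's theory of the rigid locus then spreads this flexibility along the leaves.

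\subsubsection*{Discussion of optimality}
The conclusion of Theorem \ref{thm:main} is false for $k=1$, see \cite[Theorem 1.1(i)]{Us2}. If $M$ is geometrically bounded, it is false for $k=n$, see \cite{Ch1,Ch2}. For such $M$, the only codimension that remains undecided is $k=2$, for $n\geq3$.

\subsection*{An application}
Let $Z^{2n}(a)$ be the product of $\R^{2n-2}$ with the open disk of area $a$.

\medskip
\noindent{\bf Question B:} Does every closed coisotropic submanifold of $\R^{2n}$ resist being squeezed into $Z^{2n}(a)$, for small $a$?
\medskip

Compact subsets of $Z^{2n}(a)$ have displacement energy at most $a$. So the answer is yes whenever $e(N)>0$. In general it is no.

\begin{cor}\label{cor:squeeze}
For $4\leq k\leq n-1$ there is a non-empty, closed, connected coisotropic submanifold $N\sub\R^{2n}$ of codimension $k$ such that, for every $a>0$, some symplectomorphism of $\R^{2n}$ maps $N$ into $Z^{2n}(a)$.
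\end{cor}

In particular, every symplectic capacity takes arbitrarily small values on the neighborhoods of this submanifold.

\subsection*{Further research}
In codimension two the method gives only a stable statement. The proof of Theorem \ref{thm:main} applies equally to $N^0\x S^1\sub\C P^{n-k}\x\R^4\x T^*S^1$, so the stable displacement energy of $N^0$ vanishes. We do not know whether $e(N^0)=0$. The construction also relies on a function that vanishes to infinite order. It says nothing about Question A for real analytic submanifolds.

\subsection*{Related results}
Positivity of $e(N)$ for \emph{stable} coisotropic submanifolds was proved, under various hypotheses on $M$ and $N$, by Ginzburg \cite{Gi}, building on Bolle \cite{Bo}, and by Kerman \cite{Ke} and Usher \cite{Us1}. The last article also treats some totally geodesic characteristic foliations. For regular submanifolds, Swoboda and Ziltener \cite{SZ} obtained refined energy bounds and non-squeezing theorems, and Usher \cite{Us2} showed that $\delta$ is non-degenerate. For arbitrary closed coisotropic submanifolds, leafwise fixed points exist if the Hamiltonian flow is $C^0$-small \cite{Zi2}. Moreover, all their points are \emph{locally} rigid in the sense of \cite{Us3}. By Theorem \ref{thm:main}, this local rigidity does not globalize.

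The closest earlier counterexample is due to Ginzburg and G\"urel \cite{GG}. They found a hypersurface in $\R^{2n}$ and Hofer-small diffeomorphisms without leafwise fixed points on it. Like every closed hypersurface in $\R^{2n}$, it has positive displacement energy. Submanifolds with $e(N)=0$ were known among non-Lagrangian submanifolds of half dimension \cite{LS} and among nowhere coisotropic or generic ones \cite{Gu,Us2}. There are also weightless Lagrangians in certain symplectizations, which are not geometrically bounded, see \cite[Section 4]{Ch2}.

Several ingredients of the proof come from earlier work. The rigid locus and Lemma \ref{le:soft} are Usher's \cite{Us2,Us3}. The commutator estimate in the Key Lemma goes back to Eliashberg and Polterovich \cite{EP}. Suspensions are used to squeeze or displace sets in \cite{LM,Sc}, and positive loops are the source of contact squeezing in \cite{EKP}. Averaging of Hamiltonian loops appears in \cite{Po2}.

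\subsection*{Organization of the article}
Section \ref{sec:back} fixes conventions and introduces soft points and small paths. In Section \ref{sec:reduction} we reduce the problem to finding certain small paths for a submanifold of codimension two, and we construct the submanifold and the paths. Section \ref{sec:proofs} deduces the results stated above. The appendix contains the proof of Usher's lemma and the construction of the family of Lagrangian surfaces from which the examples are assembled.

\section{Background}\label{sec:back}

\subsection*{Notation, coisotropic submanifolds}
All data are smooth unless stated otherwise. A manifold is called closed if it is compact and has no boundary. Our sign convention is $dH=\om(X_H,\cdot)$, and $\phi_H^t$ denotes the flow of $H$. Points of $\R^4$ are written $w=(q,p)\in\R^2\x\R^2$, and $\om=dq\wedge dp=d\lambda$ with $\lambda:=-p\,dq$. We identify $\R^2$ with $\{p=0\}$. For $a\in\R^2$ we define the box
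\[B_\rho(a):=\big\{(q,p)\,\big|\,|q-a|<\rho,\ |p|<\rho\big\}.\]

A submanifold $N$ is coisotropic if $TN^\om\sub TN$. Its \emph{leaves} are those of the foliation tangent to $TN^\om$. Suppose that $N$ is also a closed subset. Then the flow of a Hamiltonian that vanishes on $N$ preserves each leaf. Any two points of a leaf are related by a composition of such flows, with autonomous and compactly supported Hamiltonians. The isotopies generated by Hamiltonians vanishing on $N$ form a group under pointwise composition. This group is normalized by the symplectomorphisms that preserve $N$.

\subsection*{The Hofer norm and soft points}
The Hofer norm $\|\phi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all compactly supported $H$ with $\phi_H^1=\phi$. It is subadditive and invariant under inversion and conjugation.

Let $N\sub M$ be a closed subset. We call a point of $M$ \emph{soft} for $N$ if it has an open neighborhood $U$ with the following property:
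\begin{equation}\label{eq:soft}
\forall\eps>0\ \ \exists f\in\Ham(M):\quad\|f\|<\eps,\quad f(U)\cap N=\emptyset.
\end{equation}
The other points form a closed subset $R\sub N$, the \emph{rigid locus}. If a point is soft for $N\cap W$ in some open subset $W\sub M$, then it is soft for $N$ in $M$. The next result follows from \cite[Section 4]{Us2} and \cite{Us3}. We include its short proof in Appendix \ref{subsec:soft}.

\begin{lemma}[Usher]\label{le:soft}
\begin{enumerate}[(a)]
\item The Hofer closure of $\Ham(M\wo N)$ in $\Ham(M)$ contains $\Ham(M\wo R)$.
\item If $H\in C^\infty_{\mathrm c}(M,\R)$ vanishes on $R$, then its flow preserves $R$.
\end{enumerate}
\end{lemma}

By (b), the rigid locus of a closed coisotropic submanifold is a union of leaves.

\subsection*{Small paths and loops}
Let $X$ be a connected, non-compact symplectic manifold. A path $\psi=(\psi_t)$ in $\Ham(X)$ has a unique compactly supported Hamiltonian $H_t$. We put
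\[G^\psi_t:=H_t\circ\psi_t.\]
This function generates the vector field $(d\psi_t)^{-1}\partial_t\psi_t$. For a second path $\psi'$ and a symplectomorphism $\gamma$ of $X$ we have
\begin{equation}\label{eq:product}
G^{\psi\psi'}_t=G^\psi_t\circ\psi'_t+G^{\psi'}_t,\qquad G_t^{\gamma\psi\gamma^{-1}}=G^\psi_t\circ\gamma^{-1}.
\end{equation}

We call a path $(\psi_t)_{t\in\R}$ \emph{$\eps$-small} if there is a function $K\colon\R\x[0,1]\x X\to[-\eps,\eps]$, with support over a compact subset of $X$, such that $\psi_t$ is the time-one map of the time-dependent Hamiltonian $K(t,\cdot,\cdot)$, for every $t$. Let $s\mapsto\psi_{t,s}$ be the flow of this Hamiltonian. Variation of constants gives
\begin{equation}\label{eq:G}
G^\psi_t(z)=\int_0^1(\partial_tK)\big(t,s,\psi_{t,s}(z)\big)\,ds.
\end{equation}
We speak of an \emph{$\eps$-small loop} if $K$ can be chosen to be $1$-periodic in $t$ and to vanish for $t$ near $\Z$.

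Reparametrization in $t$, pointwise inversion, and conjugation by a symplectomorphism of $X$ preserve $\eps$-smallness. The pointwise product of an $\eps$-small and an $\eps'$-small path is $(\eps+\eps')$-small. Most importantly, \emph{a concatenation of any number of $\eps$-small loops is an $\eps$-small loop.}

\section{Reduction to codimension two}\label{sec:reduction}

Soft points will be detected by the following criterion.

\begin{lemma}\label{le:susp}
Let $X$ be as above, $N\sub X$ a closed subset, and $U\sub X$ an open subset. Suppose that for every $\eps>0$ there is an $\eps$-small path $\psi$ such that, for all $t\in\R$,
\begin{equation}\label{eq:positive}
z\in U,\quad\psi_t(z)\in N\quad\Longrightarrow\quad\tfrac12<G^\psi_t(z)<\tfrac32.
\end{equation}
Let $D\sub\C$ be the open unit disk. Then every point of $U\x(0,1)$ is soft for $N\x(-1,1)$ in $X\x D$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:susp}]
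Given a point of $(0,1)$, let $V$ be a small disk around it on which $|\arg\zeta|<1/2$. We write $t:=|\zeta|^2/2$ and choose $\chi\in C^\infty_{\mathrm c}\big((0,1/2),[0,1]\big)$ such that $\chi(t)=1$ for $\zeta\in V$. For $\psi$ and $K$ as above, let $\Psi$ be the time-one map of the Hamiltonian $(s,z,\zeta)\mapsto\chi(t)K(t,s,z)$ on $X\x D$. Then $\|\Psi\|\leq2\eps$. The function $t$ is conserved, so (\ref{eq:G}) gives
\[\Psi(z,\zeta)=\big(\psi_t(z),\,e^{-iG^\psi_t(z)}\zeta\big),\qquad\forall(z,\zeta)\in X\x V.\]
If $z\in U$ and the first component lies in $N$, then the second has argument in $(-2,0)$ and is not real. So $\Psi(U\x V)$ misses $N\x(-1,1)$.
\end{proof}

\subsection*{The submanifold}
The building block is a family of Lagrangian surfaces $\La_c$ whose topology changes at $c=0$. A certain loop on $\La_c$ bounds a disk in $\La_c$ for $c<0$, and encloses a varying area $\kappa(c)$ for $c>0$. We write $o:=(0,2)\in\R^2$. The following result is proved in Appendix \ref{subsec:block}.

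\begin{prop}\label{prop:block}
There exist numbers $c_0>0$ and $0<r<1/4$, subsets $\La_c\sub\R^4$ for $|c|<c_0$, a compact disk $\Delta\sub\La_0$, and a smooth function $\kappa\colon(-\infty,c_0)\to\R$ with the following properties.
\begin{enumerate}[(a)]
\item Outside a fixed compact subset of $B_1(0)$, each $\La_c$ agrees with $\R^2$. The set $\mathcal A:=\{(c,w)\,|\,w\in\La_c\}$ is a closed subset and a three-dimensional submanifold of $(-c_0,c_0)\x\R^4$. Away from $\{0\}\x\partial\Delta$, the projection $\mathcal A\to(-c_0,c_0)$ is a submersion with Lagrangian fibers.
\item The sets $\La_0\wo\Delta$ and $\La_c$, $c\neq0$, are connected. The disk $\Delta$ is contained in an open Lagrangian disk $\Delta^+\sub B_1(0)$.
\item The function $\kappa$ vanishes on $(-\infty,0]$, but on no interval $(0,\eta)$.
\item For every $\eta\in(0,c_0)$ there are functions $A^c_t\colon\R^4\to\R$, smooth in $(c,t,w)\in(-\infty,c_0)\x[0,1]\x\R^4$ and supported in $B_{5/2}(0)$, such that:
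\begin{itemize}
\item $A^c_t=0$ for $c\leq-\eta$, and $A^c_t$ vanishes on $\La_c$ for $|c|<c_0$;
\item $\phi^1_{A^c}$ is the identity on $B_r(o)$;
\item the integral of $\lambda$ over the loop $t\mapsto\phi^t_{A^c}(o)$ is $\kappa(c)$.
\end{itemize}
\end{enumerate}
\end{prop}

It is essential that $r$ does not depend on $\eta$.

We fix $m\geq1$. Let $S\sub\C^{m+1}$ be the sphere of radius $14$, and $Y:=S/S^1=\C P^m$ its symplectic quotient. We regard the ball $T:=\{x\in\C^m\,|\,|x|<13\}$ as an open subset of $Y$, via the symplectic embedding $x\mapsto\big[x:\sqrt{14^2-|x|^2}\big]$.

We choose functions $L_1,\ldots,L_J$ on $Y$ whose Hamiltonian vector fields span every tangent space. For $j\leq2m$ we require that $L_j$ has compact support in $T$ and agrees on $\{|x|\leq12\}$ with the linear function that generates the $j$-th coordinate vector field of $\R^{2m}=\C^m$. By (c) there is an open interval $I\sub(0,c_0)$ on which $\kappa'$ has no zero. We fix $\kappa_0\in\kappa(I)$. If $s_0>0$ is small enough, there are functions $F_1,\ldots,F_{2J}\colon Y\to I$ satisfying
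\begin{equation}\label{eq:F i}
\kappa\circ F_{2j-1}=\kappa_0+s_0L_j,\qquad\kappa\circ F_{2j}=\kappa_0+\sqrt2\,s_0L_j.
\end{equation}
The group $\Gamma:=s_0(\Z+\sqrt2\,\Z)$ is dense in $\R$.

We also choose $F=F_0\colon Y\to(-c_0,c_0)$ as follows. It is constant outside $\{|x|\leq2\}$ and a non-increasing function of $|x|$ on $T$. Its zero set is $\{|x|=1\}$, and $0$ is a regular value. For $v\in\R^{2m}$ with $|v|<2$, let $F^v\colon Y\to\R$ be the function $F(\cdot-v)$, extended by a constant. We put
\begin{gather*}
a_i:=(10i,0)\quad(0\leq i\leq2J),\qquad a':=(20J+10,2),\qquad a:=(-10,2),\\
\mu:=r/3,\qquad B':=B_r(a'),\qquad B:=B_{\mu r}(a),\qquad\Om:=B_{20J+20}(0),\\
X:=T\x\Om,\qquad Q:=T\x B,\qquad U:=\{|x|<1\}\x B.
\end{gather*}
Let $\Sigma\sub\R^4$ be a Lagrangian torus that agrees with $\R^2$ in $\Om$, for example a product of two suitable plane curves. For $x\in Y$ we define $\Sigma^v(x)$ by making the following replacements in $\Sigma$:
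\begin{itemize}
\item in $B_1(a_i)$ we replace $\R^2$ by $a_i+\La_{F_i(x)}$ (\emph{block $i$}, for $0\leq i\leq2J$);
\item in $B_\mu(a')$ we replace $\R^2$ by $a'+\mu\La_{F^v(x)}$ (the \emph{small block}).
\end{itemize}
Finally, we define
\[N^v:=\big\{(x,w)\in Y\x\R^4\,\big|\,w\in\Sigma^v(x)\big\}.\]
We denote by $N^\flat$ the set obtained in the same way without the small block.

To treat all blocks at once, we write $F_*$ for the function of a block, and $\La^*_c$ for its translated and possibly rescaled copy of $\La_c$. We set $\kappa_*:=\mu^2\kappa$ for the small block and $\kappa_*:=\kappa$ for the others.

\begin{lemma}\label{le:coiso}
The sets $N^v$ and $N^\flat$ are closed coisotropic submanifolds of $Y\x\R^4$ of codimension two.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:coiso}]
These sets are compact and agree with $Y\x\Sigma$ outside the blocks. Over a block they are the preimage of a copy of $\mathcal A$ under the map $(x,w)\mapsto(F_*(x),w)$. This map is transverse to that copy, by Proposition \ref{prop:block}(a) and because $0$ is a regular value of $F_*$. So we have submanifolds of codimension two.

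Consider a point where $F_*(x)\neq0$, or where $w$ is not on the copy of $\partial\Delta$. Near it, the submanifold is the zero set of two functions $f_i(F_*(x),w)$, where $f_1(c,\cdot)$ and $f_2(c,\cdot)$ cut out the Lagrangian $\La_c^*$ regularly. Their Hamiltonian vector fields are
\begin{equation}\label{eq:char}
\big(\partial_cf_i\cdot X_{F_*},\ X_{f_i(c,\cdot)}\big),\qquad c=F_*(x).
\end{equation}
These preserve $F_*$, and their second components are tangent to $\La^*_c$. So the submanifold is coisotropic at such points. These points are dense, and coisotropy is a closed condition.
\end{proof}

\subsection*{Holonomy}
We fix a block and a number $\eta$, and carry the functions of Proposition \ref{prop:block}(d) over to the block. This gives $A^c_t(w-a_i)$ for block $i$, and $\mu^2A_t^c\big((w-a')/\mu\big)$ for the small block. The time-one maps fix the box $B_r(a_i+o)$, respectively $B_{\mu r}(a'+\mu o)$.

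The box $B$ can be slid into this box without touching any block. For block $i$ we slide it along the line $q_2=2$. For the small block we first slide it up to the line $q_2=2+2\mu$, and then along that line. This motion is induced by a Hamiltonian isotopy of $\R^4$ that preserves $\R^2$ and is supported near the track of $B$, as one sees by cutting off linear functions of $p$. Composing the above functions with the time-one map of this isotopy, we obtain functions $\hat A^c_t$ with the following properties:
\begin{itemize}
\item They vanish on $\La^*_c$ and near all other blocks, and they are zero for $c\leq-\eta$.
\item They are supported in a compact set $\Om'\sub\Om$ that contains $B$ and is independent of $\eta$ and of the block.
\item The time-one map of $\hat A^c$ is the identity on $B$, and the integral of $\lambda$ over the orbit of the center of $B$ is $\kappa_*(c)$.
\end{itemize}
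For $s\geq0$ we denote by $t\mapsto\alpha^s_t$ the flow on $Y\x\R^4$ of the Hamiltonian
\begin{equation}\label{eq:alpha}
(t,x,w)\mapsto\hat A_t^{F_*(x)-s}(w).
\end{equation}
For $s=0$ this Hamiltonian vanishes on $N^v$.

\begin{lemma}\label{le:hol}
On $Y\x B$ we have $\alpha_1^s=\phi^1_{\kappa_*\circ(F_*-s)}\x\id$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:hol}]
The number $c:=F_*(x)-s$ is conserved. So $w$ follows the flow of $\hat A^c$, while $x$ moves along $X_{F_*}$ for the total time
\[\sigma(c,w):=\int_0^1(\partial_c\hat A^c_t)\big(\phi^t_{\hat A^c}(w)\big)\,dt.\]
By (\ref{eq:G}), $\sigma(c,\cdot)$ is the function $G$ of the path $c\mapsto\phi^1_{\hat A^c}$. This path is stationary on $B$, so $\sigma(c,\cdot)$ is constant on $B$. Let $y_c$ be the orbit of the center of $B$. We have $\hat A^c_t(y_c(t))=0$. Indeed, this holds for $c\neq0$, since the flow preserves $\La^*_c$ or $\hat A^c=0$, and then for $c=0$ by continuity. Differentiating in $c$, we get $\partial_c\hat A^c_t=\om(\partial_cy_c,\partial_ty_c)$ along $y_c$. Therefore
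\[\sigma(c,\cdot)|_B=\frac d{dc}\int_{y_c}\lambda=\kappa_*'(c).\]
The lemma follows.
\end{proof}

We apply this with $s=0$ to the blocks $2j-1$ and $2j$, and take products of powers. By (\ref{eq:F i}), for every $s\in\Gamma$ we obtain a diffeomorphism $\gamma_j^s$, generated by a Hamiltonian that vanishes on every $N^v$, such that
\begin{equation}\label{eq:gamma}
\gamma^s_j=\phi^s_{L_j}\x\id\quad\text{on }Y\x B.
\end{equation}
For $j\leq2m$ it preserves $X$. Given $b\in\Gamma^{2m}$, we put
\[\gamma^b:=\gamma_1^{b_1}\cdots\gamma_{2m}^{b_{2m}},\qquad\tau^b:=\phi^{b_1}_{L_1}\cdots\phi^{b_{2m}}_{L_{2m}}.\]
Then $\gamma^b=\tau^b\x\id$ on $Q$, and $\tau^b(x)=x+b$ whenever $|x|+|b|\leq12$.

\begin{lemma}\label{le:Theta}
For every $v\in\Gamma^{2m}$ with $|v|<2$ there is a symplectomorphism of $X$ that is the identity on $Q$ and maps $N^0\cap X$ onto $N^v\cap X$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:Theta}]
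We repeat the construction of $\gamma^v$, with $N^\flat$ in place of $N^v$ and $B'$ in place of $B$. The box $B'$ is slid to the left along the line $q_2=2$, so that all supports avoid $B$. The result is a symplectomorphism $\Theta$ that preserves $X$ and $N^\flat$, is the identity on $Y\x B$, and equals $\tau^v\x\id$ on $Y\x B'$. Outside $Y\x B'$, both $N^0$ and $N^v$ agree with $N^\flat$. The small block lies in $B'$, and $F\circ(\tau^v)^{-1}=F^v$. Hence $\Theta(N^0)=N^v$.
\end{proof}

Let $\Delta_1$ and $\Delta_2$ be the copies of $\Delta$ in block $0$ and in the small block.

\begin{lemma}\label{le:leaves}
Every point of $N^0$ outside $F^{-1}(0)\x(\Delta_1\cup\Delta_2)$ lies on a leaf that meets $U$. Moreover, $N^0$ is connected.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:leaves}]
Suppose that such a point $(x,w)$ lies over a block, and put $c:=F_*(x)$. By Proposition \ref{prop:block}(b), some path in the smooth part of $\La_c^*$ leads from $w$ to the boundary of the block. By (\ref{eq:char}) and compactness of $Y$, it lifts to a path in the leaf through $(x,w)$. Outside the blocks, $N^0$ is the product of $Y$ with a connected Lagrangian surface. So in all cases the set of $x'\in Y$ for which $(x',a)$ lies on the given leaf is non-empty. By (\ref{eq:gamma}), its closure is invariant under the flows of all $L_j$, and therefore equals $Y$. The first statement follows.

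We have also shown that the component of $N^0$ containing $Y\x\{a\}$ contains every point outside $F^{-1}(0)\x(\Delta_1\cup\Delta_2)$. The latter set has dimension $2m+1<\dim N^0$. So there is no other component.
\end{proof}

\subsection*{Small loops}
We call a loop $\xi$ in $\Ham(X)$ \emph{split} with respect to $N^v$ if it is stationary near $t=1/2$ and the following holds:
\begin{itemize}
\item For $t\in[0,1/2]$ its Hamiltonian vanishes on $N^v\cap X$.
\item For $t\in[1/2,1]$ we have $\xi_t=\theta_t\x\id$ on $Q$, where $\theta$ is a path in $\Ham(T)$.
\end{itemize}

\begin{lemma}[Key Lemma]\label{le:key}
For every $\eps>0$ there exist $v\in\Gamma^{2m}$ with $|v|<2$ and an $\eps$-small loop $\xi$ that is split with respect to $N^v$, such that all $\theta_t$ are supported in $\{|x|\leq4\}$ and $\theta_{1/2}\neq\id$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:key}]\setcounter{claim}{0}
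Let $\nu:=\min\{\eps/208,1/10\}$. We choose $\eta\in(0,c_0)$ so small that $F<-\eta$ outside $\{|x|\leq1+\nu\}$, and $v\in\Gamma^{2m}$ with $2-\nu<|v|<2$. Let $\alpha^s_t$ be the flows of (\ref{eq:alpha}) for block $0$. Let $\beta$ be the time-one map of (\ref{eq:alpha}) for the small block and $s=0$. They are supported in
\[\{|x|\leq1+\nu\}\x\Om'\qquad\text{and}\qquad\{|x-v|\leq1+\nu\}\x\Om',\]
respectively. Since $F-2c_0<-\eta$, we have $\alpha_1^{2c_0}=\id$.

We define a loop $u$ in $\Ham(X)$ as follows. During $[0,1/2]$ it runs through the path $t\mapsto\alpha^0_t$. During $[1/2,1]$ it returns to the identity along the path $s\mapsto\alpha_1^s$, $0\leq s\leq2c_0$. We parametrize it so that it is stationary near $0$, $1/2$ and $1$. We put
\[\xi_t:=u_t\,\beta\,u_t^{-1}\beta^{-1}.\]
For $t\leq1/2$ the Hamiltonian of $u$ vanishes on $N^v$. Since $\beta$ preserves $N^v$, the same is true for $\xi$. For $t\geq1/2$, Lemma \ref{le:hol} shows that $u_t$ and $\beta$ are of product form on $Q$, with first factors supported in $\{|x|\leq4\}$. So $\xi$ is split, and
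\[\theta_{1/2}=hh'h^{-1}h'^{-1},\qquad\text{where }h:=\phi^1_{\kappa\circ F},\quad h':=\phi^1_{\mu^2\kappa\circ F^v}.\]

\begin{claim}\label{cl:small}
The loop $\xi$ is $\eps$-small.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:small}]
We multiply the linear function $4\nu\,\om(v/|v|,x)$ by a cutoff function on $X$ that equals $1$ near $\{|x|\leq5\}\x\Om'$. The result $H$ satisfies $|H|\leq52\nu$. Let $\beta_s:=\phi_H^s\beta\phi_H^{-s}$. The support of $\beta_1$ lies over a ball of radius $1+\nu$ whose center has norm $|v|+4\nu>2+3\nu$. So it is disjoint from the support of every $u_t$. Hence
\[[0,1]\ni s\mapsto u_t\,\beta_{1-s}\,u_t^{-1}\beta_{1-s}^{-1}\]
is a path from the identity to $\xi_t$. Its Hamiltonian $K(t,s,\cdot)$ is a sum of four terms, each of them $\pm H$ composed with a symplectomorphism. Thus $|K|\leq208\nu\leq\eps$. For $t$ near $\Z$ the path is constant, so that $K$ vanishes.
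\end{proof}

\begin{claim}\label{cl:commute}
The maps $h$ and $h'$ do not commute.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:commute}]
There is a continuous function $\vartheta$ such that
\[h(x)=e^{i\vartheta(|x|)}x,\qquad h'(x)=v+e^{i\mu^2\vartheta(|x-v|)}(x-v).\]
It vanishes on $[1,\infty)$. By Proposition \ref{prop:block}(c), there are radii $\rho<1$, arbitrarily close to $1$, with $0<|\vartheta(\rho)|<\pi$. So the support of $h$ lies in the closed unit ball and contains the unit sphere.

Suppose that $h'$ commutes with $h$. Then it preserves this support. Hence it preserves $T\cap\{|x|>1\}$, the only component of the complement that is not relatively compact in $T$. It therefore preserves the unit sphere. We take $\rho>|v|-1$ as above. The circle of radius $\rho$ around $v$ in the complex line $\C v$ meets the unit sphere in exactly two points. But $h'$ rotates this circle by an angle that is not a multiple of $\pi$, so it preserves no set of two points on it. This is a contradiction.
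\end{proof}

Claims \ref{cl:small} and \ref{cl:commute} complete the proof of Lemma \ref{le:key}.
\end{proof}

\begin{lemma}\label{le:average}
The sets $N^0\cap X$ and $U$ satisfy the hypothesis of Lemma \ref{le:susp}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:average}]\setcounter{claim}{0}
Let $\eps>0$, and let $v,\xi,\theta$ be as in the Key Lemma. It suffices to find a $3\eps$-small path satisfying (\ref{eq:positive}) for $N:=N^v\cap X$, because we may then conjugate it by the map of Lemma \ref{le:Theta}.

We say that a path $\psi$ in $\Ham(X)$ \emph{has trace} $g\colon\R\x T\to\R$ if
\[(x,w)\in Q,\quad\psi_t(x,w)\in N\quad\Longrightarrow\quad G^\psi_t(x,w)=g_t(x).\]
In this case $t\mapsto\psi_{Ct}$ has trace $Cg_{Ct}$, for every $C\in\R$. By (\ref{eq:product}), the path $\gamma^b\psi(\gamma^b)^{-1}$ has trace $g_t\circ(\tau^b)^{-1}$. Traces of loops can be concatenated. Below, all error terms are uniform in $(t,x)$, and $s$ tends to $0$ in $\Gamma\cap(0,1)$.

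\begin{claim}\label{cl:linear}
There are $2\eps$-small loops $\xi^s$ with traces $sf_t+O(s^2)$, where $f$ is a smooth function on $(\R/\Z)\x T$ with support over $\{|x|\leq4\}$, and $\bar f:=\int_0^1f_t\,dt$ is not identically zero.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:linear}]
Since $\theta_{1/2}\neq\id$, there is $j\leq2m$ such that $L:=L_j$ satisfies $L\circ\theta_{1/2}\neq L$. The loop
\[\xi^s_t:=\xi_t^{-1}\gamma_j^s\,\xi_t\,(\gamma_j^s)^{-1}\]
is $2\eps$-small and split. For $t\in[0,1/2]$ it has trace $0$. For $t\in[1/2,1]$ it acts on $Q$ by $\theta^s_t\x\id$, where $\theta_t^s:=\theta_t^{-1}\phi_L^s\theta_t\phi_L^{-s}$. The functions $G^{\xi^s}_t$ and $G^{\theta^s}_t$ generate the same vector field on the connected set $Q$, and both vanish for $x$ near $\partial T$. So they agree on $Q$. By (\ref{eq:product}),
\[G_t^{\theta^s}=G^\theta_t\circ\phi_L^{-s}-G^\theta_t\circ\theta^s_t.\]
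The right hand side is smooth in $s\in\R$ and vanishes at $s=0$. Since $\partial_s\theta^s_t|_{s=0}=X_{L\circ\theta_t}-X_L$, its derivative at $s=0$ is
\[f_t:=-dG^\theta_t(X_{L\circ\theta_t})=d(L\circ\theta_t)(X_{G^\theta_t})=\partial_t(L\circ\theta_t).\]
We put $f_t:=0$ for $t\in[0,1/2]$. Then $\bar f=L-L\circ\theta_{1/2}\neq0$.
\end{proof}

\begin{claim}\label{cl:mean}
There are a positive integer $n_0$ and $2\eps$-small loops $\psi^s$ with traces $sg_t+O(s^2)$, where $g$ is a smooth function on $(\R/\Z)\x T$ with compact support, and $\bar g:=\int_0^1g_t\,dt$ satisfies $|\bar g/n_0-1|<1/4$ on $\{|x|\leq1\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:mean}]
We extend $\bar f$ by zero to $\R^{2m}$. The translates $\bar f(\cdot-b)$, $b\in\Gamma^{2m}$, span a dense subspace of the continuous functions on the closed unit ball. To see this, consider a signed measure on the ball that annihilates them. By continuity, its convolution with $\bar f(-\,\cdot)$ vanishes. The Fourier transforms of both factors are entire, and that of $\bar f$ is non-zero. So the measure is zero, and density follows from the Hahn--Banach theorem.

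The translates with $|b|>6$ vanish on the ball. We approximate the constant $1$ by a rational combination of the others, and clear denominators. This gives $n_0$, finitely many vectors $b^i\in\Gamma^{2m}$ with $|b^i|\leq6$ (repetitions allowed), and signs, such that
\[\Big|\frac1{n_0}\sum_i\pm\bar f(x-b^i)-1\Big|<\frac14,\qquad\forall\,|x|\leq1.\]
Let $\psi^s$ be the concatenation of the loops $\gamma^{b^i}\xi^s(\gamma^{b^i})^{-1}$, each traversed forwards or backwards according to its sign, rescaled to have period one. By Claim \ref{cl:linear} it has the required form, with $\bar g=\sum_i\pm\bar f(\cdot-b^i)$.
\end{proof}

It remains to replace $g_t$ by its mean. The function $h_t:=\int_0^t(\bar g-g_{t'})\,dt'$ is $1$-periodic in $t$. We choose $\chi\in C^\infty_{\mathrm c}(\Om,[0,1])$ equal to $1$ on $B$. For each fixed $t$, let $\zeta^s_t$ be the time-$s$ map of the autonomous Hamiltonian $h_t(x)\chi(w)$. For small $s$ the path $t\mapsto\zeta^s_t$ is $\eps$-small. On $Q$ it equals $\phi^s_{h_t}\x\id$, and there (\ref{eq:G}) gives
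\[G^{\zeta^s}_t=s(\bar g-g_t)+O(s^2).\]
By (\ref{eq:product}), the $3\eps$-small path $\psi^s\zeta^s$ has trace
\[s\,g_t\circ\phi^s_{h_t}+s(\bar g-g_t)+O(s^2)=s\bar g+O(s^2).\]
After the substitution $t\mapsto t/(sn_0)$ the path is still $3\eps$-small, and has trace $\bar g/n_0+O(s)$. By Claim \ref{cl:mean}, it satisfies (\ref{eq:positive}) if $s$ is small enough.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]\setcounter{claim}{0}
We carry out the construction of Section \ref{sec:reduction} with $m:=n-k\geq1$. Let $N'\sub\C^{m+1}\x\R^4$ be the preimage of $N^0$ under the projection $S\x\R^4\to Y\x\R^4$. By Lemmas \ref{le:coiso} and \ref{le:leaves} and symplectic reduction, $N'$ is a closed, connected coisotropic submanifold of codimension three. Its leaves are the preimages of the leaves of $N^0$. Consider the map
\begin{gather*}
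\iota\colon X\x D\to\C^{m+1}\x\R^4,\\
\iota(x,w,\zeta_1+i\zeta_2):=\Big(e^{-i\zeta_1}\big(x,\sqrt{14^2+2\zeta_2-|x|^2}\big),\,w\Big).
\end{gather*}
It is an open symplectic embedding, and $\iota^{-1}(N')=(N^0\cap X)\x(-1,1)$. For real $\zeta$ the point $\iota(x,w,\zeta)$ projects to $(x,w)$. We choose an open ball $W$ that contains $N'$, $S\x\overline\Om$, and the image of $\iota$.

\begin{claim}\label{cl:R}
The rigid locus $R$ of $N'$ in $W$ is empty.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:R}]
By Lemmas \ref{le:susp} and \ref{le:average}, $R$ misses $\iota(U\x(0,1))$. Since $R$ is a union of leaves, Lemma \ref{le:leaves} implies that
\begin{equation}\label{eq:R}
R\sub S\x(\Delta_1\cup\Delta_2).
\end{equation}
Suppose that $(z,w)\in R$, with $w\in\Delta_i$. Let $\Delta_i^+$ be the corresponding copy of $\Delta^+$. We choose a compactly supported vector field on $\Delta^+_i$ whose flow carries $w$ into $\Delta_i^+\wo\Delta_i$. As $\Delta_i^+$ is Lagrangian, this field is the restriction of $X_H$, for some function $H$ that vanishes on $\Delta_i^+$ and has compact support in the block. We multiply $H$ by a cutoff function on $\C^{m+1}$ that equals $1$ near $S$, such that the product has compact support in $W$. By (\ref{eq:R}) the product vanishes on $R$, and its flow carries $(z,w)$ out of $R$. This contradicts Lemma \ref{le:soft}(b).
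\end{proof}

We define $N:=N'\x(S^1)^{k-3}\sub\R^{2n}$. This is a closed, connected coisotropic submanifold of codimension $k$. Let $W'\sub\R^{2k-6}$ be an open ball containing the torus. Every point of $N$ is soft in $W\x W'$. Indeed, it suffices to multiply the Hamiltonians given by Claim \ref{cl:R} by a cutoff function on $W'$ that equals $1$ near the torus.

After rescaling, Darboux's theorem places $W\x W'$ in the given open subset of $M$. The rigid locus of $N$ in $M$ is then empty, and the theorem follows from Lemma \ref{le:soft}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:e}]
We apply Theorem \ref{thm:main} to a Darboux ball that is so small that it is displaceable. Let $\phi\in\Ham(M)$ and $\eps>0$. There is $\psi\in\Ham(M\wo N)$ with $\|\phi\psi^{-1}\|<\eps$. Since $\phi\psi^{-1}(N)=\phi(N)$, we conclude that $\delta(N,\phi(N))=0$. So $N$ is weightless. Taking $\phi$ to displace the ball, we obtain $e(N)=0$.
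\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:squeeze}]
Let $W\sub\R^{2n-2}$ be the open ball of radius $3$. We apply Theorem \ref{thm:main} to $W$ and obtain a submanifold $N'$ of codimension $k-1$ in the unit ball. We put $N:=N'\x S^1$. We write $(q_1,p_1)$ for the first pair of coordinates on $\R^{2n-2}$, $e_1$ for the unit vector in the $q_1$-direction, and $(t,\tau)$ for the coordinates on the last factor $\R^2$.

Let $\eps>0$. As in the previous proof, there is a compactly supported Hamiltonian $H$ on $W$, of arbitrarily small Hofer length, such that $\phi^1_H(N')=N'+e_1$. After reparametrizing time we may assume that $|H|\leq\eps$, and that $H_t=0$ for $t$ near $0$ and $1$. We extend $H$ by zero to $\R^{2n-2}$, and to all $t\in\R$ by the rule $H_{t+1}(z):=H_t(z-e_1)$. For $j\in\Z$ and $t\in[j,j+1]$ we then have $\phi_H^t(N')\sub W+je_1$. Hence
\[\big|q_1(\phi_H^t(z))-t\big|\leq4,\qquad\forall z\in N',\ t\in\R.\]
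We apply to $N$, in this order, the following symplectomorphisms of $\R^{2n}$:
\begin{align*}
(t,\tau)&\mapsto(t/\eps,\ \eps\tau),\\
(z,t,\tau)&\mapsto\big(\phi_H^t(z),\ t,\ \tau-H_t(\phi_H^t(z))\big),\\
(q_1,p_1,t,\tau)&\mapsto(q_1,\ p_1+\tau,\ t-q_1,\ \tau).
\end{align*}
The image lies in $\{|t|\leq4,\ |\tau|\leq2\eps\}$. The map $(t,\tau)\mapsto(\sqrt\eps\,t,\tau/\sqrt\eps)$ takes this set into $Z^{2n}(25\pi\eps)$.
\end{proof}

\appendix

\section{Auxiliary results}\label{sec:aux}

\subsection{The rigid locus}\label{subsec:soft}
We use Banyaga's fragmentation lemma \cite{Ba}: given an open cover of a symplectic manifold, every compactly supported Hamiltonian diffeomorphism is a finite product of elements of the groups $\Ham(U)$, with $U$ in the cover.

\begin{proof}[Proof of Lemma \ref{le:soft}]
Let $\mathcal G$ be the Hofer closure of $\Ham(M\wo N)$. It is a group, since the Hofer metric is bi-invariant. Let $U$ and $f$ be as in (\ref{eq:soft}), and $\phi\in\Ham(U)$. Then $f\phi f^{-1}$ lies in $\Ham(M\wo N)$, at distance at most $2\|f\|$ from $\phi$. So $\Ham(U)\sub\mathcal G$. The sets $U$ cover $M\wo R$, and (a) follows by fragmentation.

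We turn to (b). The function $H$ is a uniform limit of functions $\chi\circ H$, where $\chi\colon\R\to\R$ vanishes near $0$. These have compact support in $M\wo R$. So by (a), $\phi:=\phi_H^t\in\mathcal G$ for every $t$. Let $U,\eps,f$ be as in (\ref{eq:soft}), and choose $\psi\in\Ham(M\wo N)$ with $\|\psi\phi^{-1}\|<\eps$. Then $\psi f\phi^{-1}$ has norm less than $2\eps$ and maps $\phi(U)$ into $M\wo N$. So $\phi$ maps soft points to soft points. The same holds for $\phi^{-1}$, and (b) follows.
\end{proof}

\subsection{A family of Lagrangian surfaces}\label{subsec:block}
We use Lagrangian surgery \cite{Po1}. Near a transverse double point of an immersed Lagrangian surface there is a Darboux chart in which the two branches are $\R^2$ and $i\R^2$. Inside an arbitrarily small ball in this chart, they can be replaced by an embedded Lagrangian cylinder, given by a fixed model up to scaling. An orientation of the cylinder induces orientations of the two branches with a definite intersection sign. Hence an orientation of the immersed surface extends over the cylinder for exactly one of the two possible signs of the double point.

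\begin{proof}[Proof of Proposition \ref{prop:block}]\setcounter{claim}{0}
We build everything ten times larger and rescale at the end. Thus $o=(0,20)$, and the boxes in (a), (b) and (d) are $B_{10}(0)$ and $B_{25}(0)$.

Let $(\rho,\vartheta)$ be polar coordinates in the $q$-plane, and $(\sigma,p_\vartheta)$ the conjugate momenta. For $C\sub[0,\infty)\x\R$ we define
\[\mathcal L(C):=\big\{(\rho u,\sigma u)\,\big|\,(\rho,\sigma)\in C,\ u\in S^1\sub\R^2\big\}.\]
Where $q\neq0$, this is the set $\{(\rho,\sigma)\in C,\ p_\vartheta=0\}$, which is Lagrangian wherever $C$ is a smooth curve.

\medskip
\noindent{\bf The curves.} Let $O$ be the open unit disk around $(0,-7)$ in the $q$-plane. We choose a function $f$ on $\R^2\wo\{0\}$ that equals $|q|$ outside a compact subset of $O$, has at least one critical point, and has only non-degenerate ones. Its gradient has degree zero on $\partial O$, so both even and odd indices occur. We fix $h\in(0,1)$ with $h|df|<1$.

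Let $g_0\colon[0,\infty)\to[0,1]$ be a continuous function with support in $(1,3)$ that equals $1-|\rho-2|$ on $[3/2,5/2]$ and is smooth away from $\rho=2$. Let $\ell$ be a simple closed curve in $(1,9)\x(0,9)$, smooth except at the point $(2,1)$, such that:
\begin{itemize}
\item $\ell$ meets the rectangle $\Pi:=[3/2,5/2]\x[0,2]$ exactly in $\{\sigma=1+|\rho-2|\}$;
\item apart from the point $(2,1)$, $\ell$ lies strictly above the graph of $g_0$;
\item $\ell$ meets $[6,8]\x[0,1]$ exactly in $[6,8]\x\{h\}$.
\end{itemize}
The union $C_0$ of $\ell$ and the graph of $g_0$ is an immersed ray with one transverse double point. Let $c_0:=1/100$, and let $\chi\in C_{\mathrm c}^\infty\big((3/2,5/2),[0,1]\big)$ be equal to $1$ on $[7/4,9/4]$. For $|c|<c_0$ we define $C_c$ by replacing $C_0\cap\Pi$ with the set of solutions in $\Pi$ of
\[(\sigma-1)^2-(\rho-2)^2+c\,\chi(\rho)=0.\]
As a function of $(\rho,\sigma)$, the left hand side has a critical zero only for $c=0$, at $(2,1)$. Its $c$-derivative there is $1$. So the curves $C_c$ fit together to a smooth surface in $(c,\rho,\sigma)$-space.

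For $c<0$, the curve $C_c$ consists of the graph of a smooth function $g_c$ and a closed curve above this graph. For $c>0$, it is a single embedded ray, which makes a detour along $\ell$. There is $d\in(0,1]$, independent of $c<0$, such that the vertical distance from the graph of $g_c$ to the closed curve is at least
\begin{equation}\label{eq:gap}
d\quad\text{over }|\rho-2|\geq1/4,\qquad\qquad2\sqrt{|c|}\quad\text{over }|\rho-2|\leq1/4.
\end{equation}
We put $r:=d/10$.

\medskip
\noindent{\bf The handles.} In $O\x\{|p|<1\}$, the set $\mathcal L(C_c)$ consists of the zero section and the graph of $h\,d|q|$. We replace the second sheet by the graph of $h\,df$. This creates transverse double points of both signs, at the critical points of $f$. We remove all of them by surgery inside $O\x\{|p|<1\}$, independently of $c$, and call the result $\La'_c$. The handles join the part of $\La_c'$ that comes from $\ell$ to the flat part $\R^2\cap\{|q|>3\}$.

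Let $\Delta$ be the image under $\mathcal L$ of the graph of $g_0|_{[0,2]}$. Prolonging this graph a little along the line $\sigma=\rho-1$, we obtain $\Delta^+$. The family $\La_c'$ has the properties (a) and (b).

Let $y\colon[0,1]\to\R^2$ parametrize the circle of radius $12$ around $(0,8)$, with $y(0)=y(1)=o$. The closed disk $Z$ that it bounds contains $\{|q|\leq4\}$ and has distance $2$ from $O$. We define
\begin{align*}
V&:=\big\{(q,p)\,\big|\,\operatorname{dist}(q,Z)<2r,\ |p|<2r\big\},\\
E&:=\big\{(q,p)\,\big|\,\operatorname{dist}(q,\partial Z)\leq2r,\ |p|\leq2r\big\}.
\end{align*}
Note that $|q|>3$ on $E$, and that $\La_c'\cap E=\R^2\cap E$ for every $c$.

\medskip
\noindent{\bf Negative $c$.} As $c\nearrow0$, the graph of $g_c$ comes arbitrarily close to the closed curve above it. Nevertheless, a box of fixed size can be moved along the graph, by the following claim.

\begin{claim}\label{cl:Xi}
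For every $\eta\in(0,c_0)$ there is a smooth family of symplectomorphisms $\Xi_c$ of $\R^4$, $-\eta\leq c\leq-\eta/2$, equal to the identity where $|q|\notin(1,3)$, such that $\Xi_c(V)\sub B_{25}(0)$ and $V\cap\Xi_c^{-1}(\La_c')=V\cap\R^2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:Xi}]
We choose a diffeomorphism $\varsigma$ of $[0,\infty)$ that is the identity outside $(3/2,5/2)$, such that $\varsigma'\leq3$ everywhere and $r\varsigma'<\sqrt{\eta/2}$ on $[7/4,9/4]$. We define $\Xi_c$ by
\[\Xi_c\big(\varsigma(\rho),\sigma,\vartheta,p_\vartheta\big):=\big(\rho,\ g_c(\rho)+\varsigma'(\rho)\sigma,\ \vartheta,\ p_\vartheta\big).\]
This map is symplectic, is the identity where $|q|\notin(1,3)$, and sends $V$ into $B_{25}(0)$. No point of $\Xi_c(V)$ lies over $O$. So a point of $V$ with $q\neq0$ is mapped into $\La_c'$ if and only if $p_\vartheta=0$ and $\big(\rho,g_c(\rho)+\varsigma'(\rho)\sigma\big)\in C_c$. Since $|\sigma|<2r$, the number $|\varsigma'(\rho)\sigma|$ is smaller than the distance in (\ref{eq:gap}). Hence the condition holds if and only if $p=0$. Near $q=0$ there is nothing to check.
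\end{proof}

\noindent{\bf Positive $c$.} Here the handles allow us to vary the area enclosed by $y$.

\begin{claim}\label{cl:field}
For every $c\in(0,c_0)$ there is a vector field $\mathcal V$ on $\R^4$ that vanishes outside $B_{19/2}(0)$, such that $\om(\mathcal V,\cdot)$ is closed near $\La_c'\cup E$ and has integral $1$ over $y$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:field}]
Before the surgery the surface is an immersed plane. The circle $y$ divides this plane into a compact part, which contains the graph of $h\,df$, and a non-compact part, which contains $O$. So every handle joins the two parts. Since double points of both signs occur, an orientation of the plane extends over at least one handle. We choose a simple closed curve in $\La_c'\cap B_9(0)$ that passes once through this handle and through no other, and that crosses $y$ once, transversely. This curve is two-sided. Hence there is a continuous map $\La_c'\to\R/\Z$ that is zero outside a thin collar of the curve and has degree $1$ on $y$.

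We extend this map to $E$, independently of $p$, and by zero to $\R^4\wo B_9(0)$. Since the circle is an absolute neighborhood retract, the map extends further to a neighborhood of the union of these closed sets. We approximate the extension by a smooth map that is zero outside $B_{19/2}(0)$. Its differential is a closed one-form with integral $1$ over $y$. We take for $\mathcal V$ the $\om$-dual of this form, cut off outside a smaller neighborhood.
\end{proof}

Let $\mathcal V_j$ be the field of Claim \ref{cl:field} for $c=2^{-j}c_0$, $j\geq1$. We choose disjoint compact intervals $I_j\sub(0,c_0)$ around these points, so short that $\om(\mathcal V_j,\cdot)$ is closed near $\La_c'\cup E$ for all $c\in I_j$. Let $\kappa_j$ be a non-zero function supported in $I_j$. For $c\in I_j$ we define $\Phi_c$ to be the flow of $\mathcal V_j$ at time $\kappa_j(c)$. For all other $c$ we put $\Phi_c:=\id$. We take each $\kappa_j$ so small that the following holds:
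\begin{itemize}
\item Up to time $\kappa_j(c)$, the flow of $\mathcal V_j$ keeps $\La_c'\cup E$ in the open set where $\om(\mathcal V_j,\cdot)$ is closed.
\item The function $\kappa_j$ and the map $(c,w)\mapsto\Phi_c(w)-w$ on $I_j\x\R^4$ have $C^j$-norm less than $2^{-j}$.
\end{itemize}
Then $\kappa:=\sum_j\kappa_j$ is smooth and satisfies (c), and $\Phi_c$ is a smooth family of diffeomorphisms, also across $c=0$. Each $\Phi_c$ is symplectic near $\La_c'\cup E$, and
\begin{equation}\label{eq:area}
\int_{\Phi_c\circ y}\lambda=\kappa(c).
\end{equation}
We define $\La_c:=\Phi_c(\La_c')$. This family inherits (a) and (b) from $\La'_c$.

\medskip
\noindent{\bf The Hamiltonians.} Let $\chi_0\in C^\infty_{\mathrm c}(B_{2r}(0),\R)$ be equal to $1$ on $B_r(0)$. For $s\in[0,1]$ we put $y^s(t):=o+s(y(t)-o)\in Z$ and
\[H^s_t(q,p):=\big\langle\dot y^s(t),p\big\rangle\,\chi_0\big(q-y^s(t),p\big).\]
This function vanishes on $\R^2$ and is supported in $V$. For $s=0$ it is zero, and for $s=1$ it is supported in $E$. Its flow translates $B_r(o)$ along the loop $y^s$, so its time-one map is the identity on this box.

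Given $\eta$, we choose $\Xi_c$ as in Claim \ref{cl:Xi}, and a function $s\colon[-\eta,-\eta/2]\to[0,1]$ that equals $0$ near $-\eta$ and $1$ near $-\eta/2$. We define
\[A^c_t:=\begin{cases}0,&c\leq-\eta,\\ H_t^{s(c)}\circ\Xi_c^{-1},&-\eta\leq c\leq-\eta/2,\\ H^1_t\circ\Phi_c^{-1},&c\geq-\eta/2.\end{cases}\]
This is smooth, because $\Xi_c=\id$ on $E$ and $\Phi_c=\id$ for $c\leq0$. It is supported in $B_{25}(0)$. It vanishes on $\La_c$, by Claim \ref{cl:Xi} and since $\La_c'\cap E\sub\R^2$.

The maps $\Xi_c$ and $\Phi_c$ are symplectic near the support of the function with which they are composed. So the flow of $A^c$ is the flow of $H^{s(c)}$ conjugated by $\Xi_c$, respectively that of $H^1$ conjugated by $\Phi_c$. Both conjugating maps fix $B_r(o)$ pointwise, and hence so does $\phi^1_{A^c}$.

For $c\leq-\eta/2$ the orbit of $o$ is constant or lies in the Lagrangian plane $\Xi_c(\R^2)$. So the integral of $\lambda$ over it is $0=\kappa(c)$. For $c\geq-\eta/2$ the orbit is $\Phi_c\circ y$, and (\ref{eq:area}) applies. This establishes (d) and completes the proof of Proposition \ref{prop:block}.
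\end{proof}

\end{document}
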